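\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title{Sharp conditions for quasisymmetric parametrization of Semmes spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\R^3/G,d_\lambda)$ be a Semmes space given by a locally contractible defining sequence of solid tori. For every $m\ge0$ we give a necessary and sufficient condition for $\R^3/G\times\R^m$ to be quasisymmetric to $\R^{3+m}$. For $m\ge1$, the Whitehead space is parametrizable exactly when $\lambda<2^{-(3+m)/2m}$, and the Bing double exactly when $\lambda<2^{-(1+m)/2m}$. The space of Antoine's $3$-necklace is quasisymmetric to $\R^3$. In genus two we find a new obstruction, which can exclude all scaling factors at once.
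\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A homeomorphism $f$ of metric spaces is \emph{quasisymmetric} if $d(x,y)\le t\,d(x,z)$ implies $d(fx,fy)\le\eta(t)\,d(fx,fz)$, for a fixed homeomorphism $\eta$ of $[0,\infty)$. Ahlfors regularity and linear local contractibility make a metric $2$-sphere quasisymmetric to the round one \cite{BK}. Semmes \cite{S} showed, by metrizing the decomposition space of the Bing double, that this fails in dimension three; see \cite{PV} for higher dimensions. Heinonen and Semmes \cite[Questions 10 and 11]{HS} asked whether the Whitehead and Bing spaces become quasisymmetrically Euclidean after multiplication by some $\R^m$. Their problem list is surveyed in \cite{DPT}.

We work in the setting of Pankka and Wu \cite{PW}. Let $\cX=(X_k)$ be a defining sequence of finite type, consisting of cubes-with-handles in $\R^3$, and let $G$ be the associated decomposition. \emph{We always assume that $\cX$ is locally contractible}, that is, each component of $X_{k+1}$ is null-homotopic in $X_k$. For $0<\lambda<1$, the Semmes metric $d_\lambda$ on $\R^3/G$ gives the components of $X_k$ size $\lambda^k$ and bounded shape. Put
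\[
Y_{\lambda,m}=(\R^3/G,d_\lambda)\times\R^m,\qquad n=3+m,\qquad p=\frac{3+m}{1+m}.
\]
For $m\ge1$ this space is homeomorphic to $\R^n$ \cite{EM}. We call it \emph{parametrizable} if it is quasisymmetric to $\R^n$.

Heinonen and Wu \cite{HW} proved that the Whitehead space is not parametrizable when $m\ge1$ and $\lambda>2^{-(3+m)/2m}$. Pankka and Wu \cite[Theorems 1.3 and 13.1]{PW} proved that if $\cX$ has order of growth at most $\gamma$ and order of circulation at least $\omega$, then parametrizability implies
\begin{equation}\label{eq:PW}
\lambda^m\omega^{(3+m)/2}\le\gamma .
\end{equation}
They also parametrized $\R^3/G$ for sequences with a flat welding structure, including necklaces of at least ten tori. They asked how sharp their obstruction is for fixed $m$, and proposed the necklace of three tori as a test. We know of no earlier parametrization of a product $Y_{\lambda,m}$ whose first factor is not itself quasisymmetric to $\R^3$.

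\subsection{}
Suppose that the components of all $X_k$ are solid tori. For a component $H$ of $X_k$, let $\cC_j(H)$ be the set of components of $X_{k+j}\cap H$. A \emph{layout} of $\cC_j(H)$ is a finite family of disjoint meridian disks $D_b$ of $H$, transverse to the cores of the tori $H'\in\cC_j(H)$, together with weights $\tau_b>0$ of sum one. The \emph{length} of $H'$ in the layout is
\[
\ell(H')=\sum_b\tau_b\,\#(D_b\cap\operatorname{core}H').
\]
We define the \emph{asymptotic growth} and the \emph{$p$-circulation} of $\cX$ by
\[
\Gamma=\lim_{j\to\infty}\Big(\max_H\#\cC_j(H)\Big)^{1/j},\qquad
\Lambda_p=\lim_{j\to\infty}\Big(\max_H\inf_{\text{layouts}}\sum_{H'\in\cC_j(H)}\ell(H')^p\Big)^{1/j}.
\]
Both limits exist, are finite, and depend only on the topology of $\cX$.

\begin{theorem}\label{thm:main}
Let $\cX$ be a locally contractible defining sequence of finite type consisting of solid tori. For $m\ge1$, the space $Y_{\lambda,m}$ is parametrizable if and only if
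\begin{equation}\label{eq:main}
\lambda^3\,\Gamma<1\qquad\text{and}\qquad\lambda^{3-p}\Lambda_p<1 .
\end{equation}
The space $(\R^3/G,d_\lambda)$ is quasisymmetric to $\R^3$ if and only if $\Lambda_3<1$.
\end{theorem}

For $m\ge1$ we have $p<3$. Thus every such space is parametrizable for small $\lambda$, even when $\R^3/G$ is not a manifold. The classical examples can be settled completely.

\begin{corollary}\label{cor:examples}
Let $m\ge1$.
\begin{enumerate}
\item For the Whitehead continuum, $Y_{\lambda,m}$ is parametrizable if and only if $\lambda<2^{-(3+m)/2m}$.
\item For the Bing double, $Y_{\lambda,m}$ is parametrizable if and only if $\lambda<2^{-(1+m)/2m}$.
\item For Antoine's necklace of $I\ge3$ tori, $(\R^3/G,d_\lambda)$ is quasisymmetric to $\R^3$ for all $\lambda$, and $Y_{\lambda,m}$ is parametrizable if and only if $\lambda^3I<1$.
\end{enumerate}
\end{corollary}

So both questions of Heinonen and Semmes have an affirmative answer, already for $m=1$, for suitable Ahlfors regular and linearly locally contractible realizations. The negative answers in \cite{HW,PW} depend on the choice of $\lambda$.

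\subsection{}
In arbitrary genus we exclude equality in \eqref{eq:PW}.

\begin{theorem}\label{thm:strict}
Let $\cX$ be locally contractible and of finite type, with order of growth at most $\gamma$ and order of circulation at least $\omega>0$. If $Y_{\lambda,m}$ is parametrizable, then $\lambda^m\omega^{(3+m)/2}<\gamma$.
\end{theorem}

By Corollary \ref{cor:examples}(1) and (2), this is optimal for every $m\ge1$. One might expect small scaling factors to suffice in every genus, which would be a quasisymmetric Edwards--Miller theorem. This is false.

\begin{theorem}\label{thm:genus2}
For every $m_0\ge1$ there is a self-similar, locally contractible defining sequence of genus two such that $Y_{\lambda,m}$ is not parametrizable for any $\lambda\in(0,1)$ and any $m\le m_0$.
\end{theorem}

We do not obtain a characterization in higher genus. For $m\ge1$, Theorem \ref{thm:genus2} shows that it would have to involve more than growth and circulation.

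\subsection{}
The necessary condition rests on the comparison of area and volume used in \cite{S,HW,PW}, together with the Meeks--Yau theorem \cite{MY}. The parametrization is built by packing thin tubes, stretching them, and removing the accumulated distortion. The stretching adapts the shear and twist of Andrews and Rubin \cite{AR}. An indefinitely continued twist has unbounded geometry, so we reverse it periodically and compensate in the next generation. Distortion is removed with Nash's spirals \cite{N}. Disjoint meridian disks also govern topological shrinkability \cite{AS,KP}, and $\Lambda_p$ is analogous to D.~Thurston's asymptotic energies of graph maps \cite{DT}.

\section{Preliminaries}\label{sec:prelim}

The \emph{children} of a component $H$ of $X_k$ are the elements of $\cC_1(H)$, and $k$ is the \emph{level} of $H$. Removing the interiors of the children leaves the \emph{block} of $H$. We use the same letter for $H$ and its image under the quotient map $\pi_G$.

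We use the smooth description of Semmes spaces, as in \cite{S}. Each $H$ has a diffeomorphism $\iota_H$ from a fixed model handlebody of its genus, and the transitions $\iota_H^{-1}\iota_{H'}$ to children range over a finite set. Up to bilipschitz equivalence, $d_\lambda$ is the completed length metric that is Euclidean outside $X_0$ and is $\lambda^k$ times the model metric on each block of level $k$.

In \cite{PW} the charts are piecewise linear and defined only on blocks, but the resulting spaces are the same. Indeed, since the children are null-homotopic, the block determines the kernel of $\pi_1(\partial H)\to\pi_1(H)$. Hence the weldings extend over the handlebodies, and the finitely many maps involved can be smoothed.

We use the following facts from \cite[Sections 6 and 7]{PW}. The space is quasiconvex and doubling. A handlebody of level $k$ has diameter comparable to $\lambda^k$, and its children lie at distance comparable to $\lambda^k$ from its boundary. The quasisymmetry class of $(\R^3/G,d_\lambda)$ does not depend on $\lambda$.

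By homotopy extension, each $H$ has a self-map that fixes $\partial H$ and is constant on every child. Thus for each $k$ there is a continuous map
\[
\Pi_k\colon\R^3/G\to\R^3
\]
that inverts $\pi_G$ outside $X_k$ and sends each component of $X_k$ into itself.

The model solid torus is $T=S^1\times D^2$, with $S^1=\R/\Z$ and coordinates $(\theta,z)$. For a descendant $H'$ of a given $H$ we write $\phi_{H'}=\iota_H^{-1}\iota_{H'}$. Only finitely many patterns $(\phi_{H'})$ occur down to a given depth, and choices are always made to depend only on the pattern.

\section{Layouts and circulation}

Layouts make sense for any link $\cL=\bigcup_i\cL_i$ in $\inter T$. Order the disks cyclically and divide $S^1$ into consecutive arcs of lengths $\tau_b$. On the $b$-th arc put $n_i(\theta)=\#(D_b\cap\cL_i)$, so that $\ell_i=\int n_i$. If $\ell_i>0$, then traveling along $\cL_i$ defines a piecewise linear map $\pi_i\colon S^1\to S^1$ of constant speed $\ell_i$, with $n_i(\theta)=\#\pi_i^{-1}(\theta)$ almost everywhere. Replacing a disk by parallel copies that share its weight changes none of these data.

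Layouts can be composed. Take layouts of $\cC_j(H)=\{H_i\}$ and of each $\cC_{j'}(H_i)$, and take points $\xi_i\in S^1$. We may assume that the disks of $H$ meet $H_i$ in meridian disks. After passing to parallel copies, an isotopy of $H_i$ matches these with the disks of its own layout, rotated by $\xi_i$. The result is a layout of $\cC_{j+j'}(H)$ with
\begin{equation}\label{eq:comp}
n_{ii'}(\theta)=\sum_{x\in\pi_i^{-1}(\theta)}n_{i'}(x+\xi_i),\qquad\ell_{ii'}=\ell_i\ell_{i'} .
\end{equation}
If $\ell_i=0$, both quantities vanish. So the sequence defining $\Lambda_p$ is submultiplicative, as is the one defining $\Gamma$, and the limits exist.

\subsection{From singular disks to layouts}
A \emph{singular meridian disk} is a smooth map $(D^2,\partial D^2)\to(T,\partial T)$, transverse to $\cL$, whose boundary is homotopic in $\partial T$ to a meridian. Its \emph{intersection vector} lists the numbers of preimages of the $\cL_i$.

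\begin{lemma}\label{lem:dehn}
If a random singular meridian disk has expected intersection vector $\eta$, then for every $\varepsilon>0$ there is a layout with $\|\ell\|_p\le\|\eta\|_p+\varepsilon$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ and $\mathcal E$ be the convex hulls of the intersection vectors of singular and of embedded meridian disks, each with the positive orthant added. They are polyhedra, because a set of nonnegative integer vectors has finitely many minimal elements.

\emph{Step 1: $\mathcal S=\mathcal E$.} We use the theorem of Meeks and Yau \cite{MY}: in a compact Riemannian $3$-manifold with strictly convex boundary, a null-homotopic smooth Jordan curve in the boundary spans an embedded disk of least area among all singular disks.

Fix weights $w_i\ge0$. Take disjoint tubes $\cL_i\times D^2$ with projections $u_i$ to $D^2$, and a smooth, compactly supported probability density $\chi$ in $\inter D^2$. Let $g_0$ be a metric on $T$ with strictly convex boundary, and consider the metric
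\[
\delta^2g_0+\sum_iw_i\,u_i^*(\chi|dz|^2).
\]
A singular disk with vector $v$ can be deformed to meet the tubes in fibers. Its area is then $w\cdot v+o(1)$ as $\delta\to0$. By the area formula, the area of an embedded minimizer is at least the $\chi$-average of its $w$-weighted intersection numbers with the links $\bigcup_i\cL_i\times\{z_i\}$. These links are isotopic to $\cL$. Hence $w$ has the same minimum on $\mathcal S$ and on $\mathcal E$, and the two sets coincide.

\emph{Step 2: making the disks disjoint.} Let $\eta^*$ minimize $\|\cdot\|_p$ on $\mathcal S$, and put $w_i=(\eta^*_i)^{p-1}$. Then $\eta^*$ also minimizes $v\mapsto w\cdot v$ on $\mathcal S$. So $\eta^*$ is a convex combination of vectors of embedded disks that have least weight among singular disks and miss every $\cL_i$ with $w_i=0$. Call such disks \emph{minimal}. Approximating the coefficients by rationals, it suffices to replace finitely many minimal disks by equally many disjoint ones with the same total vector.

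We add the disks one at a time. Let $S$ be a disjoint union of minimal disks and let $S'$ be another minimal disk. Assume that they are in general position and have disjoint boundaries. We show how to reduce the number of circles in $S\cap S'$ while keeping minimality and the total vector. Each circle bounds a subdisk in $S$ and one in $S'$. These have equal weight, since either may replace the other in a singular disk. Let $w_0$ be the least weight that occurs.

If $w_0=0$, take an innermost subdisk of weight zero and replace its partner by a push-off of it. Neither subdisk meets $\cL$.

Suppose $w_0>0$. Let $A$ be an innermost subdisk of weight $w_0$, in either surface, with partner $A^*$. Then $A^*$ contains exactly one innermost subdisk $\sigma A$. It has weight $w_0$, and $A^*\setminus\sigma A$ misses $\cL$. Choose a cycle $A_1,\dots,A_k$ of $\sigma$. Those $A_l^*$ that lie in the same surface are disjoint. Replace every $A_l^*$ by $A_l$. The new surfaces are embedded and minimal, and the total vector is unchanged. Each $A_l$ has been removed from its original surface, so no new intersections appear. The circle $\partial A_l$ disappears: immediately if $A_l\ne A_{l-1}^*$, and after rounding corners otherwise.
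\end{proof}

\subsection{Balanced layouts}
For a layout of $\cC_j(H)$ define the \emph{scales} $\mu_i$ and the \emph{load} $u$ by
\begin{equation}\label{eq:mu}
\mu_i=(\lambda^{jm}\ell_i)^{1/(1+m)},\qquad u(\theta)=\sum_in_i(\theta)\mu_i^2 .
\end{equation}
Scales multiply under composition, and $\int u=\lambda^{j(3-p)}\sum\ell_i^p$. If $\ell_i\ge\lambda^j$, then $\lambda^j\le\mu_i\le\ell_i$. The load will be the cross-sectional area needed to pack the descendants.

\begin{lemma}\label{lem:balance}
Let $m\ge0$ and assume \eqref{eq:main}. For every $\varepsilon>0$ there is $j$ such that each $\cC_j(H)$ has a layout with $u\le\varepsilon$ everywhere and $\ell_i\ge\lambda^j$ for all $i$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\delta>0$. By \eqref{eq:main} there are $j$ and layouts for which the numbers $\bar\ell_i=2\ell_i+2\lambda^j$ and their scales $\bar\mu_i$ satisfy $\sum\bar\ell_i\bar\mu_i^2\le\delta$. In particular $\bar\mu_i^3\le\delta$.

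Discard the disks on which $\sum n_i\bar\mu_i^2>\delta$ and renormalize the weights. The discarded weight is at most $1/2$, so the lengths at most double. Next push a finger of each core through consecutive disks of total weight $\lambda^j$. This increases $n_i$ by at most $2$. Now $2\lambda^j\le\ell_i\le\bar\ell_i$ and $n_i\mu_i^2\le\delta+2\delta^{2/3}$. For small $\delta$ we therefore have
\[
\ell_i\ge2\lambda^j,\qquad n_i\mu_i^2\le\tfrac18,\qquad\textstyle\int u\le\tfrac18,\qquad u\le M,
\]
with some finite $M$ independent of $H$.

\emph{Step 2.} We compose these layouts $N$ times, choosing rotations that spread out the load. Fix an integer $s$ with $2^s\ge\max\{8M,2\lambda^{-3j}\}$. Let $A_N$ be the largest $L^s$-norm of the resulting loads $u_H^N$, with $u_H^0=1$. For any rotations, $\int u_H^N\le8^{-N}$.

Choose the $\xi_i$ in \eqref{eq:comp} independently and uniformly. For fixed $\theta$, the load $S=u_H^N(\theta)$ is the sum of the independent variables
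\[
Z_i=\mu_i^2\sum_{x\in\pi_i^{-1}(\theta)}u^{N-1}_{H_i}(x+\xi_i).
\]
They satisfy $\E S\le M8^{1-N}$ and $\sum\E Z_i^s\le M8^{1-s}A_{N-1}^s$. Splitting $S=Z_i+(S-Z_i)$ in $\E S^s=\sum\E(Z_iS^{s-1})$ gives the Rosenthal-type inequality
\[
\E S^s\le2^{s-1}\Big(\sum\E Z_i^s+\E S\cdot\E S^{s-1}\Big).
\]
Hence $\E S^s\le\max\{2^s\sum\E Z_i^s,(2^s\E S)^s\}$. Integrating in $\theta$, we find rotations for which
\[
A_N\le\max\{A_{N-1}/2,\;2^sM8^{1-N}\}.
\]
Thus $A_N\le C2^{-N}$.

\emph{Step 3.} Discard the disks on which $u_H^N>\varepsilon/4$. For large $N$ their weight is at most $1/2$. All scales are at least $\lambda^{jN}$, so each torus loses length at most
\[
\lambda^{-2jN}\int_{\{u_H^N>\varepsilon/4\}}u_H^N\le C(\varepsilon)\lambda^{-2jN}2^{-sN}.
\]
This is at most $\lambda^{jN}$ for large $N$, while the lengths were at least $2^N\lambda^{jN}$. Renormalizing multiplies the load by at most $4$. So the lemma holds with $jN$ in place of $j$.
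\end{proof}

\section{A necessary condition for quasisymmetric parametrization}

In this section the genus is arbitrary. In a boundary collar of each model handlebody, fix finitely many disjoint tubes $S^1\times B$, where $B$ is a disk. We choose them so that for every $z\in B$ the curves $S^1\times\{z\}$ together form a longitude in the sense of \cite{PW}; see \cite[Lemma 12.2]{PW}. For a solid torus take a single tube parallel to the core. Let $\cL_{H',z}$ be the corresponding curves in the block of $H'$.

\begin{proposition}\label{prop:nec}
Let $f\colon Y_{\lambda,m}\to\R^n$ be quasisymmetric, and fix a meridian $\alpha$ of a model handlebody. There are $C$ and $\vartheta<1$ such that, for all $H$ and $j\ge1$:
\begin{enumerate}
\item if $m\ge1$, then $\#\cC_j(H)\le C\lambda^{-3j}\vartheta^j$;
\item if $H$ has that model, there are a random $z$ and a random singular disk in $H$ bounded by $\iota_H\alpha$ such that the expected numbers $\eta_{H'}$ of intersections with $\cL_{H',z}$, all transverse, satisfy
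\[
\sum_{H'\in\cC_j(H)}\eta_{H'}^p\le C\lambda^{j(p-3)}\vartheta^j .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k$ be the level of $H$. Rescale the domain by $\lambda^{-k}$, put $Q=[-1,1]^m$, and rescale the target so that $\diam f(H\times Q)=1$. Constants below do not depend on $H$ or $j$.

Divide $Q$ into congruent cubes $q$ of side comparable to $\lambda^j$, and put $r(H',q)=\diam f(H'\times q)$ for $H'\in\cC_j(H)$. The product of the block of $H'$ with $q$ contains a ball of radius comparable to $\lambda^j$. By quasisymmetry its image has volume at least $r(H',q)^n/C$. Hence the volume $v_j$ of $f((X_{k+j}\cap H)\times Q)$ satisfies
\[
v_j\le C\sum r(H',q)^n\le C'(v_j-v_{j+1}).
\]
It follows that, for some $\vartheta<1$,
\begin{equation}\label{eq:vol}
\sum_{H',q}r(H',q)^n\le C\vartheta^j .
\end{equation}
If $m\ge1$, the sum of $r(H',q)$ along each row of cubes is at least $1/C$. By H\"older's inequality, $\sum_qr(H',q)^n\ge\lambda^{3j}/C$ for each $H'$. This proves (1).

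For (2), fix a singular disk in the interior of the model, bounded by a push-off of $\alpha$ in the collar. Map it into $\R^n$ by $f(\pi_G\iota_H(\cdot),0)$. Finite type and quasisymmetry give this map a modulus of continuity independent of $H$. By mollification we obtain $c>0$ and a smooth $\Delta\colon D^2\to\R^n$ with $|D\Delta|\le C$ and the following property. For $|v|\le c$, the disk $f^{-1}(\Delta+v)$ lies in $\inter(H\times Q)$, and its boundary projects into the collar, where it is homotopic to $\iota_H\alpha$.

Let $\Phi\colon\R^n\to\R^3$ be $f^{-1}$ followed by the projection to $\R^3/G$ and by $\Pi_{k+j+1}$. Let $U$ be one of the tubes in $H'$, and $u\colon U\to B$ its projection. Then $|Du|\le C\lambda^{-j}$. Near $U\times\R^m$ the map $f$ is quasiconformal between Riemannian manifolds. So $u\circ\Phi\in W^{1,n}_{\rm loc}$ there, and its $n$-energy on $f(U\times q)$ is at most $C$. H\"older's inequality gives
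\[
\int_{f(U\times Q)}|D(u\circ\Phi)|^2\le C\sum_qr(H',q)^{1+m}.
\]
The same estimate holds on a slightly larger tube. We may therefore mollify $\Phi$ and keep the estimate on the preimage of $U$ near our disks.

Choose $v$ and $z$ uniformly. Extend the smooth disk $\Phi\circ(\Delta+v)$ across the collar, so that it is bounded by $\iota_H\alpha$. By Sard's theorem it is almost surely transverse to the curves. The area formula and Fubini's theorem give
\[
\eta_{H'}\le C\sum_qr(H',q)^{1+m}.
\]
There are at most $C\lambda^{-jm}$ cubes, and $m(p-1)=3-p$. So H\"older's inequality and \eqref{eq:vol} prove (2).
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{thm:main}]
For $m\ge1$, part (1) gives $\lambda^3\Gamma\le\vartheta$. The curves $\cL_{H',z}$ form a link isotopic to the link of cores. So part (2) and Lemma \ref{lem:dehn} give $\lambda^{3-p}\Lambda_p\le\vartheta$ for every $m\ge0$.
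\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strict}]
By the definition of circulation \cite[Section 9]{PW}, there are arbitrarily large $j$, and handlebodies $H$, for which $\sum\eta_{H'}\ge\omega^j/C$. The meridians involved come from finitely many classes in the models. Since $\#\cC_j(H)\le C\gamma^j$, part (2) and H\"older's inequality give $\omega^p\le\gamma^{p-1}\lambda^{p-3}\vartheta$. Raise this to the power $(1+m)/2$.
\end{proof}

\section{Packing, stretching and straightening of tubes}

Let $T(a,\rho)$ be $T$ with the flat metric $a^2d\theta^2+\rho^2|dz|^2$. Let $V(a,c)$ be $T(a,1)\times\R^m$, where $\R^m$ has the metric $\sum c_l^2dt_l^2$. A number $c$ stands for $(c,\dots,c)$.

A smooth embedding $\psi$ between flat manifolds of equal dimension is \emph{$M$-regular at scale $\rho$} if
\[
\|D\psi\|\le M,\qquad\|(D\psi)^{-1}\|\le M,\qquad\|D^2\psi\|\le M/\rho .
\]
The scale is $1$ unless another is named. Regularity passes to smaller scales, and to compositions with a controlled constant.

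Call a diffeomorphism of $T\times\R^m$ \emph{bounded} if it is bilipschitz, moves points a bounded distance, and is the identity on a uniform neighborhood of the boundary. A family of embeddings of $T\times\R^m$ is \emph{admissible} if it has the form $(h\circ(\phi_{H'}\times\id))_{H'\in\cC_j(H)}$ with $h$ bounded. Admissible families for successive generations compose to an admissible family. A family joined to $(\phi_{H'}\times\id)$ by a periodic isotopy is admissible, by isotopy extension in the compact quotient.

\subsection{Packing}
Fix an absolute constant $c_0\in(0,1)$ such that disks of radii $\rho_i$ can be placed disjointly in $\inter D^2$ whenever $\sum\rho_i^2\le c_0$. Such a constant is found by enclosing the disks in dyadic squares.

\begin{lemma}\label{lem:pack1}
Let $\phi_i\colon T\to\inter T$ be disjoint embeddings. Suppose that their cores have a layout with $J$ disks and $\ell_i>0$, and that $\sum_in_i(\theta)\rho_i^2\le c_0$ for all $\theta$. Then there is $M$ such that, for all large $a$, the family $(\phi_i)$ is isotopic to a family of $M$-regular embeddings
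\[
T(a_i,\rho_i)\to T(a,1),\qquad a_i=a\ell_i+O(1).
\]
These depend smoothly on $a$. They are local isometries except over $J$ slabs $A\times D^2$, where each $A$ is an arc of length one.
\end{lemma}

\begin{proof}
By an isotopy, make the disks equally spaced fibers of $T(J,1)$. Near each fiber, arrange that the embeddings are local isometries from $T(1,\rho_i)$ onto straight tubes perpendicular to the fiber. There is room for this by the choice of $c_0$. Now cut along the $b$-th fiber and insert a cylinder of length $(a-J)\tau_b$, through which the tubes continue straight. The maps over the $J$ original slabs do not depend on $a$.
\end{proof}

The constant $M$ may be very large. The next lemma shows that it does not grow under iteration.

\begin{lemma}\label{lem:pack}
Fix $j$, and suppose that every $\cC_j(H)$ has a layout and radii as in Lemma \ref{lem:pack1}. There is $M$ with the following property. For every $N$ and all $a\ge a(N)$, the family $(\phi_{H'})_{H'\in\cC_{jN}(H)}$ is isotopic to a family of embeddings $T(a\ell,\rho)\to T(a,1)$ that are $M$-regular at scale $\rho$. Here $\ell$ and $\rho$ are the products of the $N$ lengths and of the $N$ radii along the branch to $H'$.
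\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:pack1} successively, rescaled by the current radius. At each step the composition built so far is a local isometry except over finitely many arcs. Their number and lengths are bounded independently of $a$. For large $a$ we can rotate the next family so that its slabs avoid these arcs. Then near each point at most one of the $N$ factors fails to be a local isometry. The final circumference is $a\ell+O(1)$, and replacing it by $a\ell$ costs only an absolute factor.
\end{proof}

\subsection{Stretching}
This is the step that needs the factor $\R^m$. It trades circumference for length in a Euclidean direction, with distortion independent of the amount traded.

\begin{lemma}\label{lem:stretch}
Let $m=1$. There are $M$ and $a_0$, depending only on $\cX$, with the following property. For all $H$, $K\ge1$, $c>0$ and $a\ge Ka_0$, there is an admissible family for $\cC_2(H)$ consisting of $M$-regular embeddings
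\[
V(a/K,\,cK)\to V(a,c).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:pack1} to the children of any torus of $\cX$, using a layout with positive lengths and small radii. For $b\ge a_0$ we get disjoint embeddings $\phi_b\colon T(b,1)\to T(b,1)$, one for each child. They are uniformly regular and depend smoothly on $b$. The children are null-homotopic, so the $\theta$-coordinate of $\phi_b$ lifts to a function $\xi_b\colon T\to\R$.

\emph{Constant parameters.} Let $|\beta|<\pi/2$ and $b=a\cos\beta$. Apply in turn the shear, the embedding and the twist
\begin{equation}\label{eq:three}
\begin{gathered}
(x,t)\mapsto\big(x,\;t-\tfrac bc\,\xi_b(x)\sin\beta\big),\qquad(x,t)\mapsto(\phi_b(x),t),\\
(\theta,z,t)\mapsto(\theta+\kappa t,z,t),\quad\text{where }\kappa=\tfrac ca\tan\beta .
\end{gathered}
\end{equation}
Put $y=ct/\cos\beta$. The coordinates $\theta'$ and $t'$ of the image point satisfy
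\[
a\theta'=b\xi_b\cos\beta+y\sin\beta,\qquad ct'=-b\xi_b\sin\beta+y\cos\beta .
\]
Locally, then, the composition is $\phi_b\times\id$ followed by a rotation. It is a uniformly regular embedding $V(a\cos\beta,\,c/\cos\beta)\to V(a,c)$. It need not be admissible, because the twist is unbounded.

\emph{Slowly varying parameters.} For $K=1$ take $\beta=0$ in both generations. For $K>1$, the set $\{\cos\beta_1\cos\beta_2=1/K\}$ is a smooth closed convex curve in $(-\pi/2,\pi/2)^2$, symmetric about the origin. Parametrize it with period one so that $\beta_\nu(s+\frac12)=-\beta_\nu(s)$. Use the parameters
\[
(a,\;c,\;\beta_1)\qquad\text{and}\qquad(a\cos\beta_1,\;c/\cos\beta_1,\;\beta_2)
\]
for the first and the second generation. In both cases $\kappa(s+\frac12)=-\kappa(s)$, so $\kappa$ has mean zero.

In each map of \eqref{eq:three} evaluate the parameters at $s=t/P$, and replace $\kappa t$ by $\int_0^t\kappa(\tau/P)\,d\tau$. All three maps now commute with $t\mapsto t+P$. For large $P$ the shear is a diffeomorphism. The shear and the twist are periodically isotopic to the identity, and the middle family is periodically isotopic to the standard one. So both generations give admissible families, and so does their composition.

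Let $P\to\infty$. Near $t=t_0$, the $2$-jet of the composition approaches that of a composition of two maps with constant parameters $s=t_0/P$, up to rotations in $\theta$ and translations in $t$. The convergence is uniform in $t_0$. Since $\cos\beta_1\cos\beta_2=1/K$, each limit is a uniformly regular map $V(a/K,cK)\to V(a,c)$. So a large $P$ gives the required family.
\end{proof}

\subsection{Straightening}
Distortion can be removed by passing to a thinner tube.

\begin{lemma}\label{lem:nash}
For every $M\ge1$ there are $\sigma\ge1$, $\delta_0>0$ and $M'$ with the following property. Let $a\ge1$ and let $F\colon V(a,c)\to\R^n$ be $M$-regular. Then there is an $M'$-bilipschitz diffeomorphism $\psi$ of $V(a,c)$, equal to the identity for $|z|\ge1/2$ and moving points at most $M'$, such that for every $\delta\le\delta_0$ the map $\sigma^{-1}F\circ\psi$ is $2$-regular at scale $\delta$ on $\{|z|\le\delta\}$.
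\end{lemma}

\begin{proof}
Let $x_0,\dots,x_m$ be unit speed coordinates on the spine $\{z=0\}$. Put $\sigma=10M$ and fix a small $\varepsilon=\varepsilon(m)$. We precompose $F$ with diffeomorphisms of two kinds. Their $C^2$ bounds, and those of their inverses, will depend only on $m$, $\sigma$ and the current regularity constant.

(A) Write the pulled-back Euclidean metric along the spine as $\left(\begin{smallmatrix}E&B\\B^{\top}&W\end{smallmatrix}\right)$, where $E$ is the tangential part. It is Lipschitz in $x$. Let bars denote a close mollification, and consider
\[
(x,z)\mapsto(x-\bar E^{-1}\bar BAz,\;Az),\qquad A=\sigma(\bar W-\bar B^\top\bar E^{-1}\bar B)^{-1/2}.
\]
This map fixes the spine and brings the metric there within $\varepsilon$ of $E\oplus\sigma^2I$. As $A$ is positive definite, the linear homotopy from the identity is an isotopy on a uniform neighborhood of the spine. Cutting off its velocity field gives a diffeomorphism supported in $|z|<1/2$ that agrees with the map near the spine.

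(B) After (A), apply the spiral
\[
(x,z)\mapsto(x,\;z+\chi(z)\,\nu^{-1}e^{i\nu x_l}).
\]
Here $\chi$ is a cutoff equal to $1$ near $0$, and $\nu\in(2\pi/a)\Z$ is large. The tangential metric on the spine becomes $E+\sigma^2dx_l^2+O(\varepsilon)$.

Perform (A) and (B) for $l=0,\dots,m$, and then (A) once more. The metric along the spine is now $(E_0+\sigma^2I)\oplus\sigma^2I+O(\varepsilon)$, where $E_0\le M^2I$ is the original tangential metric. So the singular values of $\sigma^{-1}D(F\circ\psi)$ lie in $[0.9,1.1]$ on the spine. The second derivatives are bounded in terms of $M$ and $m$, and the claim follows for small $\delta_0$.
\end{proof}

\section{A sufficient condition for quasisymmetric parametrization}

We now complete the proof of Theorem \ref{thm:main}. For $m=0$ we may decrease $\lambda$ without changing the quasisymmetry class. So we assume \eqref{eq:main} for all $m\ge0$.

Take $j$ and layouts from Lemma \ref{lem:balance} with $\varepsilon=c_0/4$, and put $\rho_i=2\mu_i$. Then Lemma \ref{lem:pack} applies. We shall choose a large integer $N$ and afterwards a large number $L$. Put $k_0=jN+2m$, and call a torus a \emph{stage} if its level is a multiple of $k_0$. For a stage $H$ of level $k$ put $I_H(x,t)=(\iota_H(x),\lambda^kt)$.

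\subsection{The inductive step}
We construct embeddings $F_H\colon V(L,L)\to\R^n$ and numbers $r_H>0$ such that $F_H/r_H$ is $M_0$-regular. At level zero put
\[
F_H(\theta,z,t)=(\iota_H(\theta,z/L),t),\qquad r_H=1/L .
\]
This determines a constant $M_0\ge2$ independent of $L$.

Suppose $F_H$ is given. Lemma \ref{lem:pack} places each torus of $\cC_{jN}(H)$ in $T(L,1)$ as a tube $T(L\ell,\rho)$, where
\[
\rho=2^N\mu\le1,\qquad\mu=(\lambda^{jNm}\ell)^{1/(1+m)} .
\]
Put $K=\mu\lambda^{-jN}\ge1$, so that $\ell=\mu K^m$. Take the product with $\R^m$ and divide distances by $\rho$. The tube becomes
\[
V\big(2^{-N}LK^m,\;2^{-N}L/\mu\big).
\]
Apply Lemma \ref{lem:stretch} with this $K$ in each of the $m$ Euclidean directions in turn, leaving the other directions fixed. After $2m$ further generations the tubes are
\[
V\big(2^{-N}L,\;2^{-N}L\lambda^{-jN}\big).
\]
We have obtained an admissible family for $\cC_{k_0}(H)$.

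Let $\Psi_{H'}$ be its member for $H'$, precomposed with $t\mapsto\lambda^{k_0}t$. Since $k_0-jN=2m$, the map
\[
(\rho r_H)^{-1}F_H\circ\Psi_{H'}\colon V(2^{-N}L,2^{-N}L)\to\R^n
\]
is $M_1$-regular, where \emph{$M_1$ does not depend on $N$ or $L$}. Let $\sigma$ and $\delta_0$ be given by Lemma \ref{lem:nash} for $M_1$. Choose $N$ with $2^{-N}\le\min\{\delta_0,1/(2\sigma)\}$. Then choose $L\ge a(N)$ with $2^{-N}L\ge\max\{1,a_0\}$, so that all the lemmas apply. With $\psi$ from Lemma \ref{lem:nash}, define
\[
F_{H'}(\theta,z,t)=F_H\circ\Psi_{H'}\circ\psi(\theta,2^{-N}z,t),\qquad r_{H'}=2^{-N}\sigma\rho\,r_H .
\]
Then $F_{H'}/r_{H'}$ is $2$-regular on $V(L,L)$, which completes the induction.

From now on constants may depend on $N$ and $L$. We have $1/C\le r_{H'}/r_H\le1/2$. Only finitely many packing and stretching families occur, and the maps $\psi$ are uniformly bounded. The shrinking $z\mapsto2^{-N}z$ is realized by a fixed ambient isotopy. Therefore
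\begin{equation}\label{eq:rec}
F_{H'}=F_H\circ h_H\circ I_H^{-1}\circ I_{H'},\qquad H'\in\cC_{k_0}(H),
\end{equation}
where the $h_H$ are uniformly bounded diffeomorphisms of $T\times\R^m$.

\subsection{The limit map}
Let $f_0$ be the product of a compactly supported diffeomorphism of $\R^3$ with $\id_{\R^m}$, chosen so that $f_0I_H=F_H$ at level zero. For each stage $H$ of level $k$ put
\[
f_{k+k_0}=f_k\circ I_Hh_HI_H^{-1}\quad\text{on }H\times\R^m,
\]
and put $f_{k+k_0}=f_k$ elsewhere. By \eqref{eq:rec}, $f_kI_H=F_H$.

For $k'>k$, the diffeomorphism $F_H^{-1}f_{k'}I_H$ fixes a uniform boundary collar. It moves points at most $C\sum_i\lambda^{ik_0}\le C$. Also $|f_{k+k_0}-f_k|\le C2^{-k/k_0}$. So the $f_k$ converge uniformly to a surjection at bounded distance from the identity. The image of $H\times\{t\}$ has diameter at most $Cr_H$. Hence the limit induces a continuous surjection $f\colon Y_{\lambda,m}\to\R^n$.

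Let $y=(x,t)$, and let $H$ be a stage of level $k$ containing $x$. We claim:
\begin{enumerate}
\item[(a)] if $d(y,y')\le A\lambda^k$, then $|fy-fy'|\le C(A)r_H$;
\item[(b)] if $|fy-fy'|<r_H/C$, then $d(y,y')\le C\lambda^k$;
\item[(c)] if $H$ is the last stage containing $x$, then on $B(y,\lambda^k/C)$ the map $f$ is bilipschitz after scaling by $\lambda^k/r_H$, with a uniform constant.
\end{enumerate}
For (a), both points lie over an ancestor $H^*$ a bounded number of stages above $H$. Use the Lipschitz bound for $F_{H^*}$ and the displacement bound above.

For (b), let $H^*$ be the stage preceding $H$. Then $fy=F_{H^*}(w)$ for a point $w$ at a definite distance from the boundary. The $F_{H^*}$-image of a small ball about $w$ contains $B(fy,r_H/C)$. So $y'\in H^*\times\R^m$, and the displacement bound gives $|t-t'|\le C\lambda^k$. In (a) and (b), if the required ancestor does not exist, use instead that $f$ is at bounded distance from the identity.

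For (c), $f$ agrees on that ball with $f_{k+2k_0}$, whose derivative there is comparable to $r_H\lambda^{-k}$ in all directions. Likewise $f$ is uniformly locally bilipschitz at points with $x\notin X_0$.

The map $f$ is injective. At points with $x\in\bigcap X_k$ this follows from (b). It holds at the other points because $f$ agrees with $f_k$ off $X_k\times\R^m$ and maps $X_k\times\R^m$ into $f_k(X_k\times\R^m)$.

Given $r>0$, let $H$ be the last stage that contains $x$ and whose level $k$ satisfies $\lambda^k\ge r$. Put $s=r_Hr\lambda^{-k}$, or $s=r$ if there is no such stage. The numbers $r_H$ of consecutive stages are comparable, so (a)--(c) give
\[
B(fy,s/C)\subset f(B(y,r))\subset B(fy,Cs).
\]
Hence $d(y,y')\le d(y,y'')$ implies $|fy-fy'|\le C^2|fy-fy''|$. For a map from a connected doubling space to a doubling space, this implies quasisymmetry \cite[Theorem 10.19]{H}. Theorem \ref{thm:main} is proved. \qed

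\section{The Whitehead continuum, the Bing double and necklaces}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
In each example the children of $H$ form a closed chain of $I$ tori going once around $H$. Here $I=1$ for the Whitehead continuum and $I=2$ for the Bing double. Thus $\Gamma=I$.

Between consecutive clasps there is a meridian disk that meets one core twice and misses the others. Giving these $I$ disks equal weights, we get $\ell_i=2/I$. By \eqref{eq:comp},
\[
\Lambda_p\le I(2/I)^p .
\]

For $I=1,2$, every meridian disk of $H$ meets the cores of $\cC_j(H)$ in at least $2^j$ points. For $I=1$ this is the multiplicativity of the geometric index \cite{Sch}. For $I=2$ it follows from the Freedman--Skora lemma \cite{FS}; see \cite[Lemma 17.2]{PW}. So $\sum\ell(H')\ge2^j$ in every layout, and H\"older's inequality gives $\Lambda_p=I(2/I)^p$. Since $3-p=2m/(1+m)$, the second inequality in \eqref{eq:main} gives the stated thresholds. In both cases it implies the first inequality.

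For $I\ge3$ we have $\Lambda_3\le8/I^2<1$. If $m\ge1$ and $\lambda^3I<1$, then $\lambda^{3-p}\Lambda_p\le(2I^{-2/3})^p<1$.
\end{proof}

\section{An obstruction in genus two}

We now prove Theorem \ref{thm:genus2}. In the universal cover of a solid torus, the lifts of a child can be linked only in a line-like pattern. In genus two they can be linked in the pattern of a binary tree, and this limits how fast volume can decay along a single branch.

\subsection{The defining sequence}
Let $T$ now be a handlebody of genus two, with $\pi_1(T)=\langle a,b\rangle$. The interior of its universal cover $\tilde T$ is homeomorphic to $\R^3$, and we compactify it to $S^3$.

\begin{lemma}\label{lem:rose}
There is a null-homotopic rose $R\subset\inter T$ with two petals, with regular neighborhood $N$ and a lift $\tilde N$, such that:
\begin{enumerate}
\item $\partial\tilde N$ is $\pi_1$-injective in $S^3\setminus\inter\tilde N$;
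\item $\pi_1(\tilde N)\to\pi_1(S^3\setminus e\tilde N)$ is injective for $e=a,b$;
\item $\partial T$ and $\partial N$ are $\pi_1$-injective in $T\setminus\inter N$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a ball $B\subset\inter T$ take a rose $R_0$ whose exterior in $S^3$ has incompressible boundary. The Kinoshita theta curve with one edge collapsed will do \cite[Section 3.3]{WT}. The group $\pi_1(B\setminus R_0,*)$, with $*\in\partial B$, contains a surface group of genus two. Choose elements $u_1,u_2$ in it that generate a free group of rank two.

In $B\setminus R_0$ choose disjoint two-component links $C^a$ and $C^b$ whose components pass near $*$ and represent $u_1,u_2$. By crossing changes we may assume that each of the two links is trivial in $B$. For $e=a,b$ and $i=1,2$, join the $i$-th petal of $R_0$ by a band to the $i$-th component of $C^e$. For fixed $e$, let the two bands run in parallel: from near the vertex of $R_0$, once around the handle $e$, and back into $B$ near $*$. Let $R$ be the band sum. It is null-homotopic in $T$.

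The lift $\tilde R$ is a band sum of $\tilde R_0\subset\tilde B$ with unlinks in $a\tilde B$ and $b\tilde B$. It is isotopic to $\tilde R_0$ by an isotopy supported near these two balls and the bands. This proves (1). The translate of this isotopy by $e$ does not move $\tilde R$. In the complement of $e\tilde R_0$, the petals of $\tilde R$ represent $u_1,u_2$ up to simultaneous conjugation. This proves (2).

For $\partial N$, statement (3) follows from (1) by lifting. If it failed for $\partial T$, the loop theorem would give an essential embedded disk missing $N$. A lift of this disk cuts $\tilde T$ into two simply connected parts, each containing translates of $\tilde N$. It therefore separates $w\tilde N$ from $we\tilde N$ for some $w\in\pi_1(T)$ and $e\in\{a,b\}$. This contradicts (2).
\end{proof}

Take $\gamma$ disjoint small perturbations of $R$, with disjoint regular neighborhoods, and iterate. This gives a self-similar, locally contractible defining sequence. Each child, taken alone, lies in its parent as $N$ lies in $T$. Put
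\[
c_n=\tfrac12(1-2^{-1/n}).
\]
We show that $\gamma\le c_n^{-n}$ whenever there is a quasisymmetric $f\colon Y_{\lambda,m}\to\R^n$. Since $c_n^{-n}$ increases with $n$, choosing $\gamma$ larger than its value at $n=3+m_0$ proves Theorem \ref{thm:genus2}.

\subsection{Inessential components}
Fix a branch $H_0\supset H_1\supset\dots\supset H_J$. Let $\Phi\colon\R^n\to\R^3$ be $f^{-1}$ followed by the projection to $\R^3/G$ and by $\Pi_J$. For $k<J$ put
\[
\Omega_k=\Phi^{-1}(\inter H_k)=f(\inter H_k\times\R^m),\qquad Z=\Phi^{-1}(H_J).
\]
For $y\in Z$, let $V_k(y,\rho)$ be the component of $B(y,\rho)\cap\Omega_k$ that contains $y$, where $B(y,\rho)$ is the open ball. Call it \emph{inessential} if $\Phi$ sends all its loops to null-homotopic loops in $H_k$.

\begin{lemma}\label{lem:kraft}
Let $k\le J-2$ and suppose that $V=V_k(y,\rho)$ is inessential. Then $V$ contains finitely many disjoint inessential sets $V_{k+1}(y_i,\rho_i)$, with $y_i\in Z$ and
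\[
\sum_i\rho_i^n=c_n^n\rho^n .
\]
\end{lemma}

\begin{proof}
Lift $\Phi|V$ to a map $\tilde\Phi$ into the universal cover of $H_k$. Each point of $V\cap\Omega_{k+1}$ is sent into a unique translate $w\tilde H_{k+1}$, and we call $w$ its \emph{label}. Choose the lift so that $y$ has label $1$. Put $\varepsilon_i=c_n\rho\,2^{-i/n}$, so that $\sum_{i\ge0}\varepsilon_i=\rho/2$.

We grow a binary tree of positive words $w$ in $a$ and $b$, with points $y_w\in V\cap Z$ of label $w$. The root is $y$. If $V_{k+1}(y_w,\varepsilon_{|w|})$ is inessential, then $w$ is a leaf. Otherwise we claim that $V'=V_k(y_w,\varepsilon_{|w|})$ contains points $y_{wa},y_{wb}\in Z$ with labels $wa$ and $wb$. All the balls involved lie in $B(y,\rho/2)$, so $V'\subset V$.

To prove the claim, take a loop in $V_{k+1}(y_w,\varepsilon_{|w|})$ whose $\tilde\Phi$-image is nontrivial in $w\tilde H_{k+1}$. Let $e\in\{a,b\}$. By Lemma \ref{lem:rose}(2), this image is nontrivial in $S^3\setminus we\tilde H_{k+1}$. By parts (1) and (3) and van Kampen's theorem, it remains nontrivial in $S^3\setminus we\tilde H_J$.

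Extend $\tilde\Phi|V'$ to the ball $B(y_w,\varepsilon_{|w|})$ by the value $\infty$. The extension is continuous, because $\Phi$ maps the boundary of $V'$ in this ball into $\partial H_k$. The loop contracts in the ball. So the extension must meet $we\tilde H_J$, and the claim follows.

The label is locally constant on the compact set $V\cap Z\cap\overline{B}(y,\rho/2)$. Only finitely many labels occur there, so the tree is finite. The sets at its leaves have different labels and are therefore disjoint. Finally, $\sum2^{-|w|}=1$ over the leaves of a finite binary tree in which every other vertex has two children. Hence $\sum\varepsilon_{|w|}^n=c_n^n\rho^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus2}]
Choose $\rho_0>0$ so that the $\rho_0$-neighborhood $B^*$ of $f(X_1\times\{0\})$ lies in $\Omega_0$. For $y\in f(H_J\times\{0\})$, the set $V_0(y,\rho_0)$ is a ball, hence inessential. Iterating Lemma \ref{lem:kraft}, we find disjoint inessential sets $V_{J-1}(y_i,\rho_i)\subset B^*$ with
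\[
\sum\rho_i^n=c_n^{n(J-1)}\rho_0^n .
\]

Write $y_i=f(x_i,t_i)$ and $r_i=\diam f(H_{J-1}\times\{t_i\})$. The set $f(\inter H_{J-1}\times\{t_i\})$ is connected, contains $y_i$, and carries an essential loop. Hence $\rho_i\le r_i$. By quasisymmetry, $B(y_i,r_i/C)\subset\Omega_{J-1}$, with $C\ge1$ independent of $J$ and of the branch. So $V_{J-1}(y_i,\rho_i)$ contains $B(y_i,\rho_i/C)$, and
\[
|\Omega_{J-1}\cap B^*|\ge c_n^{n(J-1)}/C' .
\]
The $\gamma^{J-1}$ choices of $H_{J-1}$ give disjoint subsets of the bounded set $B^*$. Letting $J\to\infty$ yields $\gamma c_n^n\le1$.
\end{proof}

\end{document}
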